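# The resistance growth of random planar triangulations

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that, in the uniform infinite planar triangulation, the effective resistance between the root and the vertices at distance $r$ is almost surely of order $\log r$. For simple random walk on a uniform triangulation of the sphere with $n$ vertices, we show that the relaxation time is of order $n$, the maximal hitting time of order $n\log n$, and the cover time of order $n\log^2 n$. The proofs rest on Curien and Le Gall's description of the peeling process by its boundary length and its volume. We apply it to hulls of Brownian motion on the Riemann surface of the triangulation.

## 1. Introduction

When Angel and Schramm [AS] constructed the uniform infinite planar triangulation (UIPT), they conjectured that it is recurrent. This was proved by Gurel-Gurevich and Nachmias [GN], who extended the bounded degree theorem of Benjamini and Schramm [BS]. The quantitative form of the question asks how fast the resistance to distance $r$ diverges. The expected answer is $\log r$, as in $\mathbb Z^2$.

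To our knowledge, neither half of this prediction has been established. The lower bounds of [GN] and of Lee [Lee] lose unbounded factors because of vertices of large degree. Gwynne and Miller [GM] proved logarithmic growth for mated-CRT maps, but their coupling with the UIPT gives only an upper bound $(\log r)^\alpha$ for some $\alpha$. Such estimates determine exponents [GM, GH], but not orders of magnitude. Our purpose is to prove both halves, together with their finite-volume counterparts.

Our triangulations are of type I: loops and multiple edges are allowed. We write $T_\infty$ for the UIPT and $\rho$ for its root vertex. Every edge has unit conductance, and $R(A\leftrightarrow B)$ is the effective resistance between two sets of vertices. Let $R_r$ be the resistance between $\rho$ and the set of vertices at graph distance at least $r$ from $\rho$.

**Theorem 1.1.** *There are constants $0<c<C<\infty$ such that, almost surely, for all large $r$,*
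$$c\log r\le R_r\le C\log r .$$

Given $T_\infty$, consider simple random walk started at $\rho$. Let $G_t$ be its expected number of visits to $\rho$ during $[0,t]$, and let $H_t$ be the probability that it does not return to $\rho$ by time $t$.

**Corollary 1.2.** *There are constants $0<c<C<\infty$ such that, almost surely, for all large $t$,*
$$c\deg(\rho)\log t\le G_t\le 1/H_t\le C\deg(\rho)\log t .$$

Next let $T_n$ be a uniform rooted triangulation of the sphere with $n\ge4$ vertices. For simple random walk on $T_n$, let $t_{\rm rel}$ be the inverse of the spectral gap. Let $t_{\rm hit}$ and $t_{\rm cov}$ be the maximal expected hitting and cover times, and let $R_{\max}$ be the largest resistance between two vertices.

**Theorem 1.3.** *There are constants $0<c<C<\infty$ such that the following hold.*

(i) *We have $E[t_{\rm rel}^2]\le Cn^2$, and the sequence $n/t_{\rm rel}$ is tight.*

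(ii) *With probability tending to $1$, the three quantities*
$$\frac{R_{\max}}{\log n},\qquad \frac{t_{\rm hit}}{n\log n},\qquad \frac{t_{\rm cov}}{n\log^2n}$$
*belong to $[c,C]$.*

For planar graphs of bounded degree, the lower bound $n\log^2 n$ on the cover time is due to Jonasson and Schramm [JS]. Theorem 1.3 places the worst-case mixing time of the lazy walk between the orders $n$ and $n\log n$. This may be compared with the bound of order $n^{3/2}$ obtained for quadrangulations by Lehéricy [Leh]. We do not close this last logarithmic gap, and we do not prove that $R_r/\log r$ converges.

All our upper bounds come from one estimate. Given $T_n$, sample four independent vertices $x_1,\dots,x_4$ from the stationary distribution. Let $\mathcal R$ be the maximum of $R(A\leftrightarrow B)$ over disjoint connected sets of vertices $A\supset\{x_1,x_3\}$ and $B\supset\{x_2,x_4\}$, with $\mathcal R=0$ if there are no such sets.

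**Proposition 1.4.** *There are constants $c,C>0$ such that $P(\mathcal R>x)\le Ce^{-cx}$ for all $n$ and all $x\geq0$.*

We use a discrete analogue of the description of hulls in [CLG1]. Once the holes of a growing set are filled in, its boundary length is a Markov process, and a negative jump of size $k$ swallows a volume of order $k^2$. The companion paper [CLG2] develops this picture for Angel's peeling process [An], where it holds for every Markovian rule of growth. We exploit this freedom, and measure growth by conformal moduli instead of distances.

For the upper bounds, we grow two hulls from opposite sides of a polygon. The one of smaller conformal extent lies within a bounded modulus of the other. Hence an annulus of modulus $1$ around a boundary of length $p$ has a fair chance of containing order $p^2$ faces. For the lower bounds, rotation invariance gives newly created boundary a definite harmonic measure. Large degrees are handled by a counting argument in which vertices are split.

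Peeling along a path goes back to Benjamini and Curien [BC]. Peeling along a conformally invariant process on the Riemann surface, and its use to study harmonic measure, are due to Curien [C]. Recent preprints study scaling limits of conformal embeddings of related models [HY, HWWM, OA]. We use neither these results nor Liouville quantum gravity.

Section 2 gathers preliminaries. Proposition 1.4 is proved in Section 3. In Section 4 we construct annuli whose resistance is bounded below. The main results are derived in Section 5.

## 2. Preliminaries

The letters $c,C$ denote positive universal constants, whose values may change from line to line.

### 2.1. Hulls and enumeration

The map $T_n$ has $3n-6$ edges and $2n-4$ faces, and its law is invariant under re-rooting at a uniform oriented edge. A *hull* is a finite union $K$ of closed faces that is homeomorphic to a closed disk. Its *perimeter* is the length of the simple cycle $\partial K$, and $|K|$ is its number of faces.

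By [K], the number of rooted triangulations of the $p$-gon with $m$ inner vertices is
$$a(m,p)=\frac{p\,(2p)!}{(p!)^2}\,\frac{4^{m-1}(2p+3m-5)!!}{m!\,(2p+m-1)!!}.$$
Each has $2m+p-2$ faces. There are $a(n-1,1)$ rooted triangulations of the sphere with $n$ vertices.

Set $\Lambda=12\sqrt3$ and $h(p)=p4^{-p}\binom{2p}{p}$, with $h(p)=0$ for $p\le 0$. On the positive integers, $h$ increases, $h(p)/p$ decreases, and $h(p)\asymp\sqrt p$. For $m\ge1$,
$$a(m,p)=12^{p-1}\frac{h(p)}{h(1)}\,a(m,1)\prod_{i=1}^{p-1}\Big(1-\frac{4i+6}{3m+6i+3}\Big),\tag{1}$$
and $a(m,1)$ is a constant multiple of $\Lambda^m m^{-5/2}(1+O(1/m))$. The product in (1) is bounded below when $m\ge p^2$.

Let $\mathbf k$ be a rooted triangulation with a simple boundary of length $p$. We write $\mathbf k\subset T$ if $T$ is obtained by gluing a triangulation of the $p$-gon along $\partial\mathbf k$. We set
$$D_n(\mathbf k)=P(\mathbf k\subset T_n)/P(\mathbf k\subset T_\infty).$$

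**Lemma 2.1.** (i) *If $|\mathbf k|\le n/6$, then $D_n(\mathbf k)=1+O((|\mathbf k|+p^2)/n)$.*

(ii) *If $\eta\in(0,1]$ and $|\mathbf k|\le 2n-4-\eta n$, then $D_n(\mathbf k)\le C\eta^{-5}\min(1,n^{1/4}/h(p))$.*

*Proof.* Let $v\le3|\mathbf k|$ be the number of vertices of $\mathbf k$, and let $m=n-v$, which we may assume nonnegative. Then $P(\mathbf k\subset T_n)=a(m,p)/a(n-1,1)$. For $m\ge1$, it follows that $D_n(\mathbf k)$ is $\Lambda^{v-1}a(m,1)/a(n-1,1)$ times the product in (1). This gives (i). Since $m+p\le n$, it also gives
$$D_n(\mathbf k)\le C\Big(\frac n{m+1}\Big)^{5/2}e^{-p^2/6n},$$
which extends to $m=0$ because $a(0,p)\le a(1,p)$.

Under the assumption of (ii), either $m\ge\eta n/4$ or $p\ge\eta n/2$. In both cases the last bound is at most $C\eta^{-5}e^{-p^2/12n}$, and (ii) follows. $\square$

Given $\mathbf k\subset T_\infty$, the exterior of $\mathbf k$ is distributed as the UIPT of the $p$-gon, denoted by $T^{(p)}$. This is the local limit of large uniform triangulations of the $p$-gon. Its law is invariant under rotation of the boundary.

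### 2.2. The boundary length and the volume

We recall the peeling process, referring to [CLG2, Sections 3 and 6.1]. Start from a hull $K_0$ of perimeter $p$ whose exterior is $T^{(p)}$. To obtain $K_{j+1}$, choose an edge of $\partial K_j$, reveal the face behind it, and fill in the bounded region that this face may enclose. The choice may use the past and extra randomness, but not the exterior of $K_j$.

Write $P_j$ for the perimeter of $K_j$ and $V_j=|K_j|$. At a finite stopping time $\sigma$, the exterior of $K_\sigma$ is, given the past, distributed as $T^{(P_\sigma)}$. In $T_\infty$ we take for $K_0$ the root face with its bounded complementary components filled in. Then $P_0\le3$ and $E[V_0]<\infty$.

There is a centered probability measure $\nu$ on $\{1,0,-1,\dots\}$, with $\nu(-k)\sim ck^{-5/2}$, that describes the steps as follows. Under the *free law*, the steps are independent and of two kinds.

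- With probability $\nu(1)$, the third vertex of the revealed face is new, and the perimeter increases by $1$.
- For $k\ge0$, with probability $\nu(-k)/2$ for each of the two sides, the face encloses the next $k$ boundary edges on that side. The perimeter decreases by $k$, and the enclosed $(k+1)$-gon is filled with a Boltzmann triangulation.

This Boltzmann triangulation has $O((k+1)^2)$ faces on average, and at least $ck^2$ faces with probability at least $c$. The true probability of a possible history leading from perimeter $p$ to perimeter $p'$ is its free probability times $h(p')/h(p)$.

**Lemma 2.2.** *Starting from perimeter $p$, we have*
$$E[1/h(P_1)]\le 1/h(p)-cp^{-2},\qquad E[P_1]\ge p,$$
$$c\sqrt p\le E[P_1^2]-p^2\le C\sqrt p,\qquad E[V_1-V_0]\le C\sqrt p .$$

*Proof.* The first expectation equals $\nu((-p,\infty))/h(p)$. Since $\nu$ is centered,
$$E[P_1]-p=\sum_x\nu(x)\,x\Big(\frac{h(p+x)}{h(p)}-1\Big).$$
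The term indexed by $x$ lies between $0$ and $\nu(x)|x|\min(1,|x|/p)$, so the sum lies in $[0,Cp^{-1/2}]$. Moreover $E[(P_1-p)^2]=\sum_x\nu(x)x^2h(p+x)/h(p)\asymp\sqrt p$. Finally, $E[V_1-V_0]\le 1+C\sum_{k<p}\nu(-k)(k+1)^2$. $\square$

Let $\tau_q=\inf\{j:P_j=q\}$. The perimeter increases only by unit steps. Optional stopping applied to $P_j^2$ therefore gives $E[\sum_{j<\tau_q}\sqrt{P_j}]\le Cq^2$ for $q\ge P_0$. In particular $\tau_q<\infty$, and in $T_\infty$,
$$E[V_{\tau_q}]\le Cq^2\qquad(q\ge3).\tag{2}$$
The sequence $q^2/V_{\tau_q}$ is also tight. Indeed, by [CLG2, Theorem 1 and Section 6.1], the process $(j^{-2/3}P_{\lfloor jt\rfloor},j^{-4/3}V_{\lfloor jt\rfloor})_{t\ge0}$ converges in distribution to a càdlàg process started from $0$ whose coordinates are positive for $t>0$.

We also peel $T_n$, filling in either the smaller component or the one that does not contain a marked face. With the first rule, a history ending at a hull $\mathbf k$ with $|\mathbf k|\le n/6$ has probability $D_n(\mathbf k)$ times its probability in $T_\infty$. With the second rule, this product is an upper bound for every $\mathbf k$.

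### 2.3. The Riemann surface

Gluing equilateral triangles of side $1$ turns a triangulation into a Riemann surface. For a function $u$ on the vertices, set
$$\mathcal E(u)=\sum_{\text{edges }xy}(u(x)-u(y))^2,$$
so that $R(A\leftrightarrow B)^{-1}=\inf\{\mathcal E(u):u|_A=1,\ u|_B=0\}$. Extend $u$ affinely to each face. Its Dirichlet integral and its squared oscillation on a face are then at most $C$ times the contribution of the three sides to $\mathcal E(u)$.

The surface of $T_\infty$ is conformally equivalent to $\mathbb C$; see [GR]. For type I, this follows from recurrence [GN, St] by the affine extension above. The same holds for $T^{(p)}$ with its polygon filled in.

If $K\subset L$ are hulls, $\operatorname{mod}(K,L)$ is the modulus of the annulus between $\partial K$ and $\partial L$, and it is $0$ if these cycles meet. It depends only on the faces between them. The annulus $\{s<|z|<s'\}$ has modulus $\frac1{2\pi}\log(s'/s)$. We use three classical facts [Ah, Po].

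- *Teichmüller's theorem.* An annulus separating $\{0,z\}$ from $\{z',\infty\}$, where $|z'|\le|z|$, has modulus at most $1/2$.
- *Beurling's estimate.* If $K\subset\mathbb C$ is a continuum, the harmonic measure from $\infty$ of $F\subset\partial K$ is at most $C(\operatorname{diam}F/\operatorname{diam}K)^{1/2}$.
- *Distortion near infinity.* If $g(z)=z+O(1/z)$ is univalent on $\{|z|>s\}$, then $|g(z)-z|\le Cs$ there, and all omitted values lie in $\{|z|\le2s\}$.

Finally, the *Brownian peeling* is defined as follows. Run Brownian motion on the surface from the center of a face of $K_0$. Whenever it hits the boundary of the current hull, peel the edge that it hits. Almost surely it avoids all vertices. Up to time change, its law before leaving a hull depends only on that hull, so this is a peeling process in the above sense.

## 3. Upper bounds on resistances

### 3.1. Two competing hulls

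**Lemma 3.1.** *There are $c_1>0$ and $p_0$ such that the following holds for $p\ge p_0$. Let $K$ be a hull with exterior $T^{(p)}$. With probability at least $1/5$, every hull $L\supset K$ with $\operatorname{mod}(K,L)\ge1$ satisfies $|L|-|K|\ge c_1p^2$.*

*Proof.* Consider the following local rule, started at a boundary edge $e$. After a step that discovers a new vertex, peel one of the two new edges, chosen by a fair coin. After any other step, peel the unique new boundary edge.

Let $X_j$ and $Y_j$ be the net changes of boundary length to the left and to the right of the current edge. Under the free law, $X$, $Y$ and $X+Y$ are centered random walks in the domain of attraction of a spectrally negative $3/2$-stable law. We choose three constants in turn, so that for large $p$ each of the following events has free probability at least $0.9$.

1. For small $\varepsilon$: both $X$ and $Y$ stay above $-p/10$ until time $\varepsilon p^{3/2}$.
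2. For small $\eta<1/10$: the walk $X+Y$ hits $\delta=\lfloor\eta p\rfloor$ before that time.
3. For small $c_1$: a region with at least $c_1p^2$ faces is swallowed before $X+Y$ hits $\delta$.

The first two choices are possible by the invariance principle. For the third, the hitting time exceeds a small multiple of $p^{3/2}$ with probability at least $0.95$, and each step swallows such a region with probability at least $c(c_1p^2)^{-3/4}$. Stop when $X+Y$ hits $\delta$. Call the resulting history *good* if $X$ and $Y$ stayed above $-p/10$ and at least $c_1p^2$ faces were added. Good histories have total free probability at least $0.7$.

Now take a hull $K_0$ with exterior $T^{(q)}$, where $q=p-\delta$, and two opposite boundary edges $e,e'$. Run the local rule from $e$ and, separately on the same map, from $e'$, using independent coins. Stop each exploration when its perimeter is $p$. We obtain two hulls $K$ and $K'$, each with an exterior distributed as $T^{(p)}$.

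Two good histories, one from $e$ and one from $e'$, touch disjoint arcs of $\partial K_0$. Their concatenation is therefore a possible peeling history. Its probability is the product of their free probabilities times $h(q+2\delta)/h(q)\ge1$. When it occurs, the two separate explorations have these two histories and add disjoint sets of faces. Thus, with probability at least $0.49$, each of $K$ and $K'$ has at least $c_1p^2$ faces outside the other.

Map the surface conformally onto $\mathbb C$, sending a point of $K_0$ to $0$. After possibly exchanging the names of $K$ and $K'$, the preceding event holds together with $\max_{K'}|z|\le\max_K|z|$ with probability at least $1/5$. By Teichmüller's theorem, any hull $L\supset K$ with $\operatorname{mod}(K,L)\ge1$ contains the disk of radius $\max_K|z|$ about $0$, and hence contains $K'$. The property in the lemma depends only on the exterior of $K$, so the proof is complete. $\square$

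**Lemma 3.2.** *There is $\theta<1$ with the following property. For any peeling process started from any perimeter $p$, the time $\sigma=\inf\{j:\operatorname{mod}(K_0,K_j)\ge1\}$ satisfies*
$$E[1/h(P_\sigma)]\le\theta/h(p),$$
*with the convention $1/h(P_\infty)=0$.*

*Proof.* By Lemma 2.2 and optional stopping,
$$E[1/h(P_\sigma)]\le 1/h(p)-c\,E\Big[\sum_{j<\sigma}P_j^{-2}\Big].$$
It suffices to bound the last expectation below by $cp^{-1/2}$. For $p<p_0$ the term $j=0$ is enough.

For $p\ge p_0$, let $J=\lfloor\varepsilon p^{3/2}\rfloor$ and $J'=J\wedge\tau_{2p}$. Lemma 2.2 gives
$$E[(P_{J'}-p)^2]\le E[P_{J'}^2]-p^2\le C\varepsilon p^2,\qquad E[V_{J'}-V_0]\le C\varepsilon p^2 .$$
For a small universal $\varepsilon$, we thus have $\tau_{2p}>J$ and $V_J-V_0<c_1p^2$ with probability at least $0.9$. If the event of Lemma 3.1 also holds, then $\sigma>J$. So the sum is at least $\varepsilon p^{3/2}(2p)^{-2}$ with probability at least $0.1$. $\square$

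### 3.2. From moduli to resistances

*Proof of Proposition 1.4.* We realize $x_1,\dots,x_4$ as the origins of four independent uniform oriented edges, the first of which is the root edge. Let $f_i$ be the face to the left of the $i$-th edge. These faces are independent and uniform. If $f_2\in\{f_1,f_3\}$, then $\mathcal R\le1$, and we set $N=0$.

Otherwise, identify the surface with $\widehat{\mathbb C}$ so that the centers of $f_1$ and $f_2$ are $0$ and $\infty$. Set $r_0=\max_{f_1\cup f_3}|z|$. Inductively, let $s_l$ be the maximum of $|z|$ over all faces that meet $\{|z|\le2r_l\}$, and set $r_{l+1}=e^{2\pi}s_l$. We stop at the first index $N$ such that $\{|z|\le2r_N\}$ meets $f_2\cup f_4$.

**Step 1: $\mathcal R\le C(N+1)$.** Let $A,B$ be as in the definition of $\mathcal R$. Let $u$ equal $1$ on $A$ and $0$ on $B$, and extend it affinely. Write $\bar u(s)$ for its mean on $\{|z|=s\}$, and $I(s,s')$ for its Dirichlet integral on $\{s<|z|<s'\}$. The Cauchy–Schwarz inequality gives
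$$|\bar u(s)-\bar u(s')|^2\le\log(s'/s)\,I(s,s').\tag{3}$$
It also gives a circle of radius in $(s,2s)$ on which the squared oscillation of $u$ is at most $CI(s,2s)$. Hence every connected set crossing $\{s\le|z|\le2s\}$ contains a point $z$ with
$$|u(z)-\bar u(s)|^2\le C\,I(s,2s).\tag{4}$$

For $l<N$, let $g_l$ be a face attaining the maximum that defines $s_l$. These faces are distinct, because $s_l$ is strictly increasing. We claim that
$$|\bar u(r_l)-\bar u(r_{l+1})|^2\le C\,I(r_l,r_{l+1})+C(\operatorname{osc}_{g_l}u)^2.$$
If $s_l\le4r_l$, this follows from (3). Otherwise $g_l$ crosses both $\{2r_l\le|z|\le4r_l\}$ and $\{s_l/2\le|z|\le s_l\}$, and we combine (3) and (4). The right-hand sides sum to at most $C\mathcal E(u)$.

The union of $f_1$, $f_3$ and the edges within $A$ is connected and joins $0$ to $\{|z|=r_0\}$. On this set, $|u-1|^2\le C\mathcal E(u)$. By (3) and (4), $|\bar u(r_0)-1|^2\le C\mathcal E(u)$. Similarly, $f_2$, $f_4$ and the edges within $B$ join $\{|z|\le2r_N\}$ to $\infty$, so $|\bar u(r_N)|^2\le C\mathcal E(u)$. Adding the increments and using Cauchy–Schwarz, we get $1\le C(N+1)\mathcal E(u)$, as required.

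**Step 2: Brownian hulls detect $N$.** Run the Brownian peeling from $0$, filling in the components that do not contain $f_2$, until $f_2$ is hit. Call a *$k$-chain* a subsequence $L_0\subset\dots\subset L_k$ of the resulting hulls such that $\operatorname{mod}(L_{i-1},L_i)\ge1$ for every $i$. Let $F_k$ be the event that there is a $k$-chain with $f_3\subset L_0$ and $f_4\not\subset L_k$.

Say that $l\le N-2$ is *looped* if, after first hitting $\{|z|=3r_l/2\}$, the Brownian motion surrounds $0$ before leaving $\{r_l<|z|<2r_l\}$. Given the marked map, these events are independent and have a common, universal, positive probability.

Consider the hull at the first time the motion reaches $\{|z|=2r_l\}$. It is contained in $\{|z|\le s_l\}$, so it does not contain $f_4$. If $l$ is looped, it contains $\{|z|\le r_l\}$, and hence $f_3$. Since $r_{l+1}=e^{2\pi}s_l$, any $k+1$ looped indices produce the event $F_k$. Therefore
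$$P(N\ge C(k+1))\le2P(F_k).\tag{5}$$

**Step 3: bounding $P(F_k)$.** Fix $\eta\in(0,1]$. Given the map, the sequence of hulls is independent of $f_3$ and $f_4$. The probability that $f_3$ belongs to the last hull with fewer than $\eta n$ faces is at most $\eta$. So is the probability that $f_4$ lies outside the first hull whose complement has fewer than $\eta n$ faces.

Let $\sigma$ be the first step at which a $k$-chain with $|L_0|\ge\eta n$ is completed. Outside the two exceptional events, $F_k$ implies that $\sigma$ is finite and that $K_\sigma$ leaves at least $\eta n$ faces. Lemma 2.1(ii) yields
$$P(F_k)\le2\eta+C\eta^{-5}\,E_\infty\big[\min(1,n^{1/4}/h(P_\sigma))\big],\tag{6}$$
where $E_\infty$ refers to the Brownian peeling of $T_\infty$.

Let $p=\lceil\eta^4\sqrt n\,\rceil$. Set $\sigma_0=\tau_p$ if $p>3$, and $\sigma_0=0$ otherwise. Define
$$\sigma_{i+1}=\inf\{j>\sigma_i:\operatorname{mod}(K_{\sigma_i},K_j)\ge1\}.$$
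If $p>3$, then (2) shows that $V_{\sigma_0}<\eta n$ outside an event of probability $C\eta^7$. Thus, in both cases, outside such an event every hull of the sequence with at least $\eta n$ faces contains $K_{\sigma_0}$. Monotonicity of the modulus then gives $\sigma\ge\sigma_k$.

Since $1/h(P_j)$ is a supermartingale, $k$ applications of Lemma 3.2 give
$$E_\infty[\mathbf 1_{\{\sigma\ge\sigma_k\}}/h(P_\sigma)]\le E_\infty[1/h(P_{\sigma_k})]\le C\theta^k\eta^{-2}n^{-1/4}.$$
By (6), $P(F_k)\le C\eta+C\eta^{-7}\theta^k$. We choose $\eta=\theta^{k/8}$ and conclude by (5) and Step 1. $\square$

## 4. Lower bounds on resistances

For $p\ge3$, let $\Delta_p$ be the zigzag triangulation of the $p$-gon. It has no inner vertex, and each vertex meets at most two diagonals. Fix the center $o$ of one of its faces. Glue $T^{(p)}$ to $\Delta_p$, and let $\psi$ be a conformal map of the resulting surface onto $\mathbb C$ such that
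$$\psi(o)=0,\qquad \max_{\Delta_p}|\psi|=1.\tag{7}$$
It is unique up to rotation. For an edge $e$, let $\ell(e)$ be the diameter of $\psi(e)$ in the spherical metric.

### 4.1. The sizes of edges

**Proposition 4.1.** *For every $p\ge3$, we have $E[\sum_e\ell(e)^2]\le C$, where the sum is over all edges of $T^{(p)}$, including boundary edges.*

*Proof.* We first work with finite maps. For $m\ge p^2$, let $\Omega_m$ be the set of triangulations of the $p$-gon with $m$ inner vertices and one marked face. By (1),
$$|\Omega_{m+k}|\le C\Lambda^k|\Omega_m|\qquad(k\ge1).\tag{8}$$
Glue $t\in\Omega_m$ to $\Delta_p$. Let $\psi_t$ be a conformal map onto $\widehat{\mathbb C}$ that satisfies (7) and sends the center of the marked face to $\infty$. Define $\ell_t(e)$ accordingly, and let $S_m$ be the average over $\Omega_m$ of $\sum_{e\in t}\ell_t(e)^2$. We write $d(v)$ for the degree of $v$ in $t$, which ignores the diagonals of $\Delta_p$.

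**Small degrees.** Fix $D$. If $f$ is univalent on the unit disk and its image has spherical area $\alpha$, then for every $r<1$ the spherical diameter of $f(\{|z|\le r\})$ is at most $C_r\sqrt\alpha$. Indeed, by Cauchy–Schwarz, some circle of radius in $(r,1)$ has an image of length at most $C_r\sqrt\alpha$. When $\alpha$ is small, the image of its interior must be the small side of this curve. Otherwise the bound is trivial.

Suppose both ends of $e$ have degree at most $D$. We cover $e$ with the conical balls of radius $1/4$ about its ends, and with a bounded number of flat disks of radius $1/100$ along its middle part. We choose them so that the balls of half these radii still cover $e$. The preceding estimate shows that $\ell_t(e)^2$ is at most $C_D$ times the spherical area of the faces incident to the ends of $e$. Each face is counted at most $3D$ times. Such edges therefore contribute at most a constant $M_D$ to $S_m$.

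**Splitting a vertex.** Set $b=1000$. Let $v$ satisfy $d(v)\ge2b$, and set $k=\lfloor d(v)/2b\rfloor$. List the half-edges of $t$ at $v$ in cyclic order. If $v$ is on the boundary, begin and end with the two boundary edges. Otherwise begin at a half-edge determined by a fixed rule. Cut this list, by a fixed rule, into $2k$ consecutive blocks with sizes in $[b,2b]$. A *splitting* of $v$ is a choice of one half-edge in each block. Every half-edge at $v$ belongs to at least $b^{2k-1}$ splittings.

In the cubic map dual to $t\cup\Delta_p$, the vertex $v$ is a face and its half-edges are sides of that face. For $1\le i\le k$, draw a chord across this face between the sides chosen in blocks $i$ and $2k+1-i$. If both sides of a dual edge are chosen, use two distinct attachment points, in a fixed order. The chords do not cross, and the result is again a cubic map.

Its dual is $t'\cup\Delta_p$ for some $t'\in\Omega_{m+k}$, with the same marked face. The polygon $\Delta_p$ is unchanged because none of its corners at $v$ are separated from each other. The vertex $v$ has become a path of $k$ edges, whose vertices have degrees at most $16b+4\le20b$. The chosen edges have been opened to make room for $2k$ new triangles, each having a side on this path.

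Deleting the chords recovers $t$, $v$ and the splitting from $t'$ and the path. Every side of a new triangle has an endpoint on the path. Hence, for fixed $k$, a given edge of a given $t'$ is a side of a new triangle for at most
$$2(k+1)(20b)^k\tag{9}$$
choices of $t$, $v$ and the splitting.

**Comparing the two surfaces.** Let $s$ be the sum of $\ell_{t'}(e')$ over the sides $e'$ of the new triangles. We claim that every chosen edge $e$ satisfies
$$\ell_t(e)\le Cs.\tag{10}$$
We may assume that $s$ is small. The sides of the new triangles form a connected set, whose image lies in a closed spherical ball $B$ of radius $s$. No new triangle contains $0$ or $\infty$, so the images of the triangles also lie in $B$.

Collapsing the new triangles onto the chosen edges defines a continuous map $\pi$ between the two surfaces. It fixes $\Delta_p$ and the marked face. It maps the complement of the new triangles conformally onto the complement of the chosen edges. Thus $H=\psi_t\circ\pi\circ\psi_{t'}^{-1}$ is univalent outside $B$, and $H(B)$ is disjoint from $H(B^c)$.

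After a rotation of the sphere, the distortion estimate of subsection 2.3 gives $H=M\circ H_0$, where $M$ is a Möbius map and $H_0$ moves every point by a spherical distance at most $Cs$. Since $H$ fixes $0$ and $\infty$, we have $M=\lambda M_1$, where $M_1$ is a Möbius map within $Cs$ of the identity. Condition (7) for both surfaces gives $|\lambda|=1+O(s)$. So $H(B)$ has spherical diameter at most $Cs$. It contains $\psi_t(e)$, which proves (10).

**The recursion.** By (10), $\ell_t(e)^2\le Ck\sum_{e'}\ell_{t'}(e')^2$. We average this over the splittings that contain $e$. We then sum over $e$, over vertices $v$ with $d(v)>D\geq 2b$, and over $t$. Each splitting contains at most $2k$ edges, so (8) and (9) give
$$S_m\le M_D+\sum_{k\ge\lfloor D/2b\rfloor}\varepsilon_kS_{m+k},\qquad \varepsilon_k=Ck^3\Big(\frac{20\Lambda}{b}\Big)^k .$$
Since $20\Lambda/b<1/2$, we can fix a universal $D$ such that $\sum_{k\ge\lfloor D/2b\rfloor}(1+k)\varepsilon_k\le1/2$.

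Trivially $S_m\le Cm$, so $S^*=\sup_{m\ge p^2}(S_m-2M_D)_+/m$ is finite. The recursion gives $S^*\le S^*/2$. Hence $S_m\le2M_D$ for all $m\ge p^2$.

Finally, let $m\to\infty$. We may couple the maps so that they converge locally to $T^{(p)}$ and the marked face escapes to infinity, almost surely. By (7) and Koebe's distortion theorem, the maps $\psi_t$ form a normal family. Every limit is univalent on a surface equivalent to $\mathbb C$ and satisfies (7), so it equals $\psi$ up to rotation. Fatou's lemma completes the proof. $\square$

### 4.2. The resistance of a Brownian hull

**Proposition 4.2.** *There are an integer $\kappa$ and $c_2>0$ such that the following holds for every $p\ge3$. For the Brownian peeling of $\Delta_p\cup T^{(p)}$ started from $o$, with $K_0=\Delta_p$,*
$$P\big(R(K_0\leftrightarrow\partial K_{\tau_{2^\kappa p}})\ge c_2\big)\ge1/10 .$$

*Proof.* Identify the surface with $\mathbb C$ through $\psi$. For $1\le i\le\kappa$, the $i$-th *stage* consists of the steps after $\tau_{2^{i-1}p}$ and up to $\tau_{2^ip}$. At the end of this stage, at least half of the boundary edges are sides of faces revealed during the stage.

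Harmonic measure from $\infty$ depends only on the exterior of the hull, whose conditional law is invariant under rotation. These new edges thus have expected harmonic measure at least $1/2$. Their harmonic measure is therefore at least $1/4$ with probability at least $1/3$, and we then call the stage *successful*. It follows that, with probability at least $1/5$, at least $\kappa/6$ stages are successful.

All hulls have Euclidean diameter at least $1$. By Beurling's estimate, the union of the faces revealed during a successful stage has Euclidean diameter at least a universal constant $3\gamma$.

Parametrize the Brownian motion as a standard planar Brownian motion $\beta$. Let $\zeta$ be the first time at which it has made a loop around $\{|z|\le2\}$ lying outside this disk. By Proposition 4.1 and path continuity, there is a universal $Q$ such that, with probability at least $0.9$, the following three properties hold.

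- We have $\sum_e\ell(e)^2\le Q$.
- We have $|\beta|\le Q$ on $[0,\zeta]$.
- At most $Q$ disjoint subintervals of $[0,\zeta]$ can have images under $\beta$ of diameter at least $\gamma$.

Assume these properties, and consider a successful stage that ends before $\zeta$. Each face revealed during the stage is touched by $\beta$ during the stage. So either this part of $\beta$ has diameter at least $\gamma$, or one of these faces has Euclidean diameter at least $\gamma$. In the latter case the boundary of the face meets $\{|z|\le Q\}$, so one of its sides has $\ell(e)\ge c$. An edge borders at most two faces. Hence the number of successful stages ending before $\zeta$ is at most a universal constant $Q'$.

Choose $\kappa>6Q'$. With probability at least $1/10$, the three properties hold and $\zeta$ occurs no later than the end of stage $\kappa$. Then $\partial K_{\tau_{2^\kappa p}}$ lies in $\{|z|\ge2\}$. The function $u(z)=\min(1,(|z|-1)_+)$ equals $0$ on $K_0$ and $1$ on this cycle. It is Lipschitz for the spherical metric, so its restriction to the vertices satisfies $\mathcal E(u)\le CQ$. $\square$

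**Corollary 4.3.** *Let $p\ge3$ and $p_l=2^{\kappa l}p$. There are a peeling process of $T_\infty$ and independent events $A_1,A_2,\dots$, each of probability at least $1/10$, such that for every $l\geq 1$,*
$$R(K_{\tau_p}\leftrightarrow\partial K_{\tau_{p_l}})\ge c_2\sum_{i=1}^l\mathbf 1_{A_i}.$$

*Proof.* Peel in any way until $\tau_p$. At time $\tau_{p_{i-1}}$, glue $\Delta_{p_{i-1}}$ to the exterior in place of the current hull. Use a fresh Brownian motion on this auxiliary surface to choose the peeled edges until $\tau_{p_i}$. This is a valid rule, and the regions discovered in successive periods are independent. Let $A_i$ be the event of Proposition 4.2 for the $i$-th period. The series inequality for resistances gives the result. $\square$

## 5. Applications to random walks

*Proof of Theorem 1.3(i).* Let $\lambda_1\le\lambda_2\le\cdots$ be the nonzero eigenvalues of the identity minus the transition matrix. Let $\varphi_j$ be corresponding eigenfunctions, orthonormal for the stationary distribution. Up to an additive constant, the potential of the unit current from $x_1$ to $x_2$ is
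$$g=\frac1{2(3n-6)}\sum_j\frac{\varphi_j(x_1)-\varphi_j(x_2)}{\lambda_j}\,\varphi_j .$$
Hence $\Gamma=g(x_3)-g(x_4)$ satisfies
$$E[\Gamma^2\mid T_n]=(3n-6)^{-2}\sum_j\lambda_j^{-2}.$$

Suppose that $\Gamma>0$. By the maximum principle, the sets $A=\{g\ge g(x_3)\}$ and $B=\{g\le g(x_4)\}$ are connected and contain $x_1$ and $x_2$ respectively. Let $\tilde g$ be $g$ truncated to $[g(x_4),g(x_3)]$. Then
$$\mathcal E(\tilde g)\le\sum_{xy}(g(x)-g(y))(\tilde g(x)-\tilde g(y))=\tilde g(x_1)-\tilde g(x_2)=\Gamma,$$
so $\mathcal R\ge R(A\leftrightarrow B)\ge\Gamma$. The law of $\Gamma$ is symmetric, and Proposition 1.4 gives $E[\Gamma^2]\le 2E[\mathcal R^2]\le C$. Since $t_{\rm rel}=1/\lambda_1$, we get $E[t_{\rm rel}^2]\le Cn^2$.

For the lower bound, fix $\varepsilon>0$ and choose $l$ with $0.9^l\le\varepsilon$. Apply Corollary 4.3 with $p=\lceil\eta\sqrt n\,\rceil$. By (2) and the tightness statement following it, we can choose $\eta$ and then $\eta'$ small enough that, for large $n$, with probability at least $1-3\varepsilon$,
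$$R(K_{\tau_p}\leftrightarrow\partial K_{\tau_{p_l}})\ge c_2,\qquad V_{\tau_{p_l}}\le\eta n,\qquad V_{\tau_p}\ge\eta'n .$$
If $\eta$ is small enough, Lemma 2.1(i) shows that the same event has probability at least $1-4\varepsilon$ in $T_n$.

On this event there is a function of energy at most $1/c_2$ that equals $0$ on the vertices of at least $\eta'n$ faces, and $1$ on the vertices of at least half of the faces. Its stationary variance is at least $c\eta'$. The variational formula for $\lambda_1$ gives $t_{\rm rel}\ge c\eta'n$. $\square$

*Proof of Theorem 1.3(ii).* Let $x,y$ attain $R_{\max}$. Given $T_n$, the event $\{x_1=x_3=x,\ x_2=x_4=y\}$ has probability at least $(6n)^{-4}$. Proposition 1.4 therefore implies, for a suitable constant $C_1$,
$$P(R_{\max}>C_1\log n)\le C/n.\tag{11}$$

Next apply Corollary 4.3 with $p=3$, and take the largest $l$ such that $p_l\le n^{1/10}$. By (2) and a binomial estimate, with probability at least $1-Cn^{-c}$ the hull $K=K_{\tau_{p_l}}$ satisfies
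$$|K|\le n^{3/10},\qquad R(\rho\leftrightarrow\partial K)\ge c\log n.$$
By Lemma 2.1(i), the same holds in $T_n$. On this event, all but $O(n^{3/10})$ vertices are at resistance at least $c\log n$ from $\rho$.

The uniform distribution on vertices is at most $6$ times the stationary one. Thus two independent uniform vertices are at resistance at least $c\log n$, except with probability $Cn^{-c_3}$ for some $c_3>0$. Sampling $\lfloor n^{c_3/3}\rfloor$ vertices, we obtain with probability tending to $1$ a set $U$ of this size whose pairwise resistances are all at least $c\log n$. Together with (11), this proves the assertion on $R_{\max}$.

The commute time between $x$ and $y$ is $2(3n-6)R(x\leftrightarrow y)$, which gives the assertion on $t_{\rm hit}$. Matthews' inequality gives $t_{\rm cov}\le(1+\log n)\,t_{\rm hit}$; see [LP]. Conversely, by [KKLV], for every set $U$ of vertices, $t_{\rm cov}$ is at least a universal constant times $\log|U|$ times the smallest commute time between distinct points of $U$. This gives $t_{\rm cov}\ge cn\log^2n$. $\square$

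*Proof of Theorem 1.1.* Apply Corollary 4.3 with $p=3$. By the law of large numbers, (2) and the Borel–Cantelli lemma, almost surely for all large $l$,
$$R(\rho\leftrightarrow\partial K_{\tau_{p_l}})\ge cl,\qquad V_{\tau_{p_l}}\le p_l^3 .$$
All vertices of this hull are within distance $3p_l^3$ of $\rho$. Hence $R_r\ge cl$ when $r>3p_l^3$. Since $p_l$ grows geometrically, the lower bound follows.

For the upper bound, let $B_r^\bullet$ be the union of the faces having a vertex at distance less than $r$ from $\rho$, with the bounded complementary components filled in. This is a hull whose boundary vertices are at distance $r$, so $R_r\le R(\rho\leftrightarrow\partial B_r^\bullet)$. The formula of [M] for the law of its volume gives $E|B_r^\bullet|\le Cr^4$.

Take $n=r^{11}$, and let $\mathbf k$ range over the possible values of $B_r^\bullet$ with $|\mathbf k|\le r^5$. For large $r$, Lemma 2.1(i) gives $P(B_r^\bullet=\mathbf k)\le2P(\mathbf k\subset T_n)$. The events $\{\mathbf k\subset T_n\}$ are disjoint, because $\mathbf k$ is then the ball of radius $r$ with every complementary component but the largest filled in. On each of them, $R(\rho\leftrightarrow\partial\mathbf k)\le R_{\max}$. By (11),
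$$P(R_r>11C_1\log r)\le P(|B_r^\bullet|>r^5)+C/n\le C/r .$$
We conclude by the Borel–Cantelli lemma along powers of $2$ and the monotonicity of $R_r$. $\square$

*Proof of Corollary 1.2.* The walk reaches distance $t+1$ before returning to $\rho$ with probability $1/(\deg(\rho)R_{t+1})$. Hence $1/H_t\le\deg(\rho)R_{t+1}$. Decomposing at the last visit to $\rho$ up to time $t$ gives $G_tH_t\le1$.

For the lower bound, take $r=\lfloor t^{1/7}\rfloor$. The bound on $E|B_r^\bullet|$ and the Borel–Cantelli lemma give $|B_r^\bullet|\le Cr^5$ for all large $r$, almost surely. The expected time to reach distance $r$ is then at most $3|B_r^\bullet|R_r\le Cr^6$. For large $t$, this time therefore exceeds $t$ with probability at most $1/2$.

The expected number of visits to $\rho$ before reaching distance $r$ is $\deg(\rho)R_r$ when starting from $\rho$, and no larger from any other vertex. The Markov property at time $t$ gives
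$$\deg(\rho)R_r\le G_t+\tfrac12\deg(\rho)R_r,$$
and Theorem 1.1 completes the proof. $\square$
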